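\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\fk{\mathfrak k}
\newcommand\ft{\mathfrak t}
\newcommand\fl{\mathfrak l}
\newcommand\fh{\mathfrak h}
\newcommand\fa{\mathfrak a}
\newcommand\fu{\mathfrak u}
\newcommand\fz{\mathfrak z}
\newcommand\X{\mathfrak X}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cP{\mathcal P}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cV{\mathcal V}
\newcommand\cZ{\mathcal Z}
\newcommand\hQ{\widehat Q}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\SO{\operatorname{SO}}
\newcommand\SU{\operatorname{SU}}
\newcommand\SL{\operatorname{SL}}
\newcommand\quo{/\!/}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
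\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\title[Hamiltonian manifolds of complexity one]{Classification of simply connected Hamiltonian manifolds of complexity one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Key words and phrases}: Hamiltonian actions, complexity, Weyl groups of $G$-varieties, central automorphisms}
\thanks{{\it 2020 Mathematics Subject Classification.} 53D20, 14L30, 14M27}

\begin{document}
\begin{abstract}
Let $K$ be a connected compact Lie group. A Hamiltonian $K$-manifold has complexity one if its general reduced space is a surface. We classify compact simply connected Hamiltonian manifolds of complexity one for arbitrary $K$, in terms of their local models. Special reduced spaces are allowed to be points. We show that such a point can be canonically replaced by the curve of Borel invariants of an affine homogeneous vector bundle, so that the orbit space becomes a sphere bundle over the moment polytope. Using Weyl groups and root systems of $G$-varieties, we prove that this bundle, with suitable labels, determines the manifold, and that all locally realizable data occur. This is the analogue in complexity one of Delzant's conjecture, proved by Knop and Losev.
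\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Throughout, $K$ is a connected compact Lie group and $G$ is its complexification. We choose a maximal torus $T\subset K$, a Borel subgroup $B\supset T$ of $G$, and an invariant scalar product on $\fk$, by which $\fk^*$ is identified with $\fk$. The dominant chamber is denoted by $\ft_+$.

\subsection{Definition of the invariants}\label{SS_def}
Let $M$ be a connected Hamiltonian $K$-manifold with moment map $\mu$. Let $\psi(x)$ be the point where $K\mu(x)$ meets $\ft_+$. Put $\cP=\psi(M)$ and $M_\lambda=\psi^{-1}(\lambda)/K$. We call $M$ {\it convex} if $\cP$ is convex and $\psi:M\to\cP$ is proper and open with connected fibers. Compact manifolds are convex, and for them $\cP$ is a polytope, see \cite{Sj2}, \cite{Kn4}.

Let $\mu(x)=\lambda\in\ft_+$. Put $L=K_\lambda$, $H=K_x$ and $V=\ker d_x\mu/\fl x$. The $H$-module $V$ is symplectic, hence unitary. The pair $(H,V)$, up to $L$-conjugacy, is the {\it type} of the orbit $Kx$. The affine homogeneous vector bundle
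$$X=L^c*_{H^c}V$$
is the {\it model variety} of the orbit. Its complexity and its weight lattice $\X$ do not depend on $x$, so we regard them as invariants of $M$. The complexity is half the dimension of a general $M_\lambda$.

Suppose that $M$ is convex of complexity one. The rational functions on $X$ invariant under $B\cap L^c$ form the function field of a curve $C_X\cong\mathbb P^1$. Each $M_\lambda$ is either a point or a closed oriented surface. Following \cite{KT1}, we call $\lambda$, and the orbits over it, {\it short} in the first case and {\it tall} in the second. A tall orbit is {\it exceptional} if $V^H=0$. The symplectic area of $M_\lambda$ is denoted by $\rho(\lambda)$.

Our first result says that a short orbit remembers the surfaces that collapse to it.

\begin{Thm}\label{Thm_bundle}
The projection of the set of tall orbits to $\cP$ extends canonically to a locally trivial topological bundle $\hQ(M)\to\cP$ of closed oriented surfaces. The fiber over a short point is identified with $C_X$, where $X$ is the model variety. This identification is canonical up to the action of $\Aut^{L^c}(X)$ on $C_X$.
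\end{Thm}

We call a convex manifold of complexity one {\it admissible} if the fibers of $\hQ(M)$ are spheres. This is automatic if there is a short orbit. By \cite{Li}, a compact manifold of complexity one is admissible iff it is simply connected.

\begin{defi}
The {\it skeleton} $S\subset\hQ(M)$ is the union of the exceptional orbits and of the fibers over short points. An {\it isomorphism} of skeleta is a homeomorphism over $\cP$ that preserves the types of exceptional orbits and, on each short fiber, is induced by an equivariant isomorphism of model varieties.
\end{defi}

\begin{defi}
A {\it painting} of $S$ is a continuous map $S\to S^2$ that is injective on each fiber of $S\to\cP$ and preserves the orientation of each short fiber.
\end{defi}

Since $\cP$ is convex, for admissible $M$ there is an orientation preserving trivialization $\hQ(M)\cong\cP\times S^2$, unique up to homotopy. So the skeleton of $M$ has a painting, well defined up to homotopy through paintings.

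\subsection{Main results}
\begin{Thm}\label{Thm_unique}
Let $M_1,M_2$ be compact simply connected Hamiltonian $K$-manifolds of complexity one. They are isomorphic iff they have the same $\cP,\X,\rho$, and there is an isomorphism of their skeleta under which their paintings are homotopic through paintings. If there is a short orbit, the condition on $\rho$ may be omitted.
\end{Thm}

By a {\it locally realizable datum} we mean a convex polytope $\cP\subset\ft_+$, a lattice $\X$, a function $\rho$ on $\cP$ and a space $S$ over $\cP$, equipped with the following structure. The polytope is covered by convex relatively open sets $O$. For each $O$, the space $S|_O$ is identified with the skeleton of an admissible manifold with invariants $O,\X,\rho|_O$. On overlaps these identifications differ by isomorphisms of skeleta.

\begin{Thm}\label{Thm_exist}
Every locally realizable datum, together with any painting of $S$, comes from a compact simply connected Hamiltonian $K$-manifold of complexity one.
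\end{Thm}

Thus the manifolds with a given datum correspond bijectively to the homotopy classes of paintings of $S$ modulo automorphisms of $S$. The curves $C_X$ cannot be left out of this description.

\begin{Cor}\label{Cor_example}
Let $K=\SO(3)\times (S^1)^2$. There are infinitely many pairwise nonisomorphic compact Hamiltonian $K$-manifolds of dimension $10$ and complexity one that have the same $\cP,\X,\rho,S$, and whose open subsets of tall orbits are isomorphic as Hamiltonian manifolds.
\end{Cor}

We do not list the locally realizable data. Nor do we classify manifolds that are not simply connected; these have no short orbits.

\subsection{Motivations and known results}
Weyl groups of $G$-varieties are a tool for classifying actions. This is the motivation of Losev's paper \cite{Lo1}, where they are computed for homogeneous spaces and affine homogeneous vector bundles. As is recalled there, a combinatorial classification can be expected in complexity $0$ and $1$. In these cases the embeddings in a given birational class were described by Luna and Vust \cite{LV} and by Timashev \cite{Ti}.

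Affine homogeneous vector bundles are also the local models of Hamiltonian manifolds, and in complexity $0$ their theory has led to a complete classification. Delzant \cite{De} treated tori and conjectured that in general $\cP$ and $\X$ determine the manifold. Losev \cite{Lo2} proved the local statement. Knop \cite{Kn5} deduced the global one, using the root systems of the local models.

In complexity one, Karshon \cite{Ka} classified circle actions on $4$-manifolds. Karshon and Tolman classified torus actions locally over $\cP$ in \cite{KT1}, and globally in \cite{KT2}, \cite{KT3} under the assumption that all orbits are tall. Skeleta of a special class of torus actions with short orbits are studied in \cite{Liu}. For nonabelian groups, Chiang \cite{Ch} classified actions of $\SU(2)$ and $\SO(3)$ on $6$-manifolds, where $\cP$ is a segment.

The main difficulty for general $K$ lies in the short orbits. Their model varieties are the smooth affine varieties of complexity one without nonconstant invariants. Examples are $\SL_3/T^c$ and the quotients of $\SL_2$ by finite subgroups. We treat all of them uniformly.

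Several ideas are borrowed. Skeleta and paintings in the tall case, and the strategy of first discarding the symplectic form and then passing to the orbit space, are due to Karshon and Tolman. The use of a sheaf of orbit preserving maps goes back to Haefliger and Salem \cite{HS}. Its description by a root system follows Knop's work \cite{Kn5} in complexity $0$; Weyl groups of Hamiltonian manifolds were introduced in \cite{Kn6}. The passage from germs to global maps in Subsection \ref{SS_lift} is a version of Gromov's theorem on flexible sheaves, \cite{Gr}, Section 2.2.

\subsection{The structure of the paper}
Section \ref{S_known} collects the results that we quote, and Section \ref{S_local} describes models of complexity one. Theorem \ref{Thm_bundle} is proved in Section \ref{S_bundle}. In Section \ref{S_roots} we construct the root system of $M$ and use it to lift maps of orbit spaces. The remaining results are proved in Section \ref{S_main}.

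\section{Notation and conventions}
Lie algebras are denoted by German letters, and complexifications by the superscript $c$. The unipotent radical of $B$ is $U$. An isomorphism of Hamiltonian manifolds is an equivariant symplectomorphism commuting with the moment maps.

{\bf Weights.} A character $\chi$ of $T$ is regarded as an element of $\ft$ by $\chi(\exp\xi)=e^{i(\chi,\xi)}$. An {\it eigenfunction} of weight $\chi$ on a $G$-variety is a nonzero regular function with $f(bx)=\chi(b)^{-1}f(x)$ for $b\in B$.

{\bf Unitary modules.} Hermitian products are linear in the first argument. The symplectic form on a unitary $H$-module $V$ is normalized so that the moment map satisfies $(\mu_V(v),\xi)=i\langle\xi v,v\rangle$ for $\xi\in\fh$.

{\bf The set $\cP$.} The words ``open'' and ``interior'' are understood in the relative sense. A function on $\cP$ is {\it smooth} if it is the restriction of a smooth invariant function on $\fk$. Its composition with $\psi$ is then smooth.

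\section{Known results and constructions}\label{S_known}
\subsection{Introduction}
We recall Knop's results on the root system of a $G$-variety, and then the relation between Hamiltonian manifolds and their model varieties. In this section the complexity is arbitrary.

\subsection{Root systems of $G$-varieties}
Let $X$ be a smooth irreducible affine $G$-variety with weight lattice $\X$. Put $\fa=\X\otimes\C$ and $A=\Hom(\X,S^1)$. The Weyl group $W_X$ is a reflection group in $\fa$, and its elements are restrictions of elements of the Weyl group of $G$; see \cite{Lo1}, Subsections 1.1 and 3.2.

A $G$-automorphism $\gamma$ of $X$ is {\it central} if there is $t\in A^c$ such that $f\circ\gamma=\chi(t)^{-1}f$ for every eigenfunction $f$, where $\chi$ is the weight of $f$. We identify $\gamma$ with $t$. A {\it tail} of $X$ is a weight $\chi_1+\chi_2-\chi_3$ such that $\chi_3$ is a highest weight in the product of the isotypic components of $\C[X]$ of highest weights $\chi_1,\chi_2$.

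\begin{Prop}[\cite{Kn3}, Theorem 1.3 and Sections 5, 6]\label{Prop_Knop1}
There is a base $\Pi_X\subset\X$ of a root system with Weyl group $W_X$ that has the following properties. The coroots are integral on $\X$. The set $\Pi_X$ and the tails span the same convex cone and the same lattice. The central automorphisms form the subgroup $\bigcap_{\sigma\in\Pi_X}\ker\sigma$ of $A^c$, and they commute with all $G$-automorphisms. The set $\Pi_X$ does not change under \'etale $G$-morphisms.
\end{Prop}

Let $\fa^r\subset\fa$ be the complement of those root hyperplanes of $G$ that do not contain $\fa$. Let $\mu^c$ be the moment map of $T^*X$. Let $E\subset T^*X$ consist of the covectors that annihilate $\fu x$, where the base point $x$ ranges over a sufficiently small $B$-stable open subset. The restriction of $\mu^c$ to $\ft^c$ defines a surjection $\nu:E\to\fa$.

\begin{Prop}[\cite{Kn1}, \cite{Kn2}]\label{Prop_Knop2}
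There is a $G$-invariant morphism $\widehat\psi:T^*X\to\fa/W_X$ which is induced by $\nu$ on $E$. The set $E\cap(\mu^c)^{-1}(\fa^r)$ is dense in a component $\widetilde R$ of $(\mu^c)^{-1}(\fa^r)$. The group $Z_G(\fa)$ acts on $\widetilde R$ through $A^c$, and $\widehat\psi^{-1}(\fa^r/W_X)=G*_N\widetilde R$, where $N/Z_G(\fa)=W_X$.
\end{Prop}

\subsection{Models and their reduced spaces}
Let $H\subset K$ be a closed subgroup and $V$ a unitary $H$-module. The corresponding {\it model} is the Hamiltonian manifold
$$Y=\{(k,\eta,v)\in K\times\fk\times V\mid \eta-\mu_V(v)\in\fh^\perp\}/H,\qquad \mu[k,\eta,v]=\Ad(k)\eta .$$
Its {\it central orbit} is $K[1,0,0]$. We put $\delta_t[k,\eta,v]=[k,t^2\eta,tv]$.

Let $x\in\mu^{-1}(\lambda)$ be a point of a Hamiltonian manifold, and let $L,H,V$ be as in Subsection \ref{SS_def}. By the normal form theorem (see \cite{Sj2}), a neighborhood of $Lx$ in the cross-section $\mu^{-1}(\fl)$ is isomorphic to a neighborhood of the central orbit in the model for $L,H,V$, with the moment map shifted by $\lambda$. We call such an isomorphism a {\it chart}. It allows us to assume in local questions that $\lambda=0$ and $L=K$.

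Put $X=G*_{H^c}V$ and define $q:Y\to X$ by $q[k,\eta,v]=[k,v]$. The covector $(-i\eta,\langle\cdot,v\rangle)$ at $(k,v)\in G\times V$ descends to $X$. This gives an embedding $\iota:Y\to T^*X$ with $\mu^c\circ\iota=-i\mu$. It makes
$$T^*X=G*_{H^c}((\fh^\perp)^c\oplus V\oplus V^*)$$
the complexification of $Y$, see \cite{Kn5}, Section 3.

\begin{Prop}\label{Prop_GIT}
The set $\cP=\psi(Y)$ is the cone spanned by the weights of eigenfunctions on $X$. Let $\lambda\in\cP$, $L=K_\lambda$ and $P=L^cB$. There is a rational $\lambda'\in\cP$, arbitrarily close to $\lambda$, with $K_{\lambda'}=L$ and the following properties. Let $\mathcal R_n$ be the space spanned by the eigenfunctions of weight $n\lambda'$, and let $X^\lambda$ be the union of the sets $X_f=\{f\ne0\}$ for $f\in\mathcal R_n$, $n>0$.
\begin{enumerate}
\item The map $q$ sends $\mu^{-1}(\lambda)$ to $X^\lambda$ and induces a homeomorphism $Y_\lambda\to\operatorname{Proj}\bigoplus_n\mathcal R_n$, which is holomorphic for the reduced K\"ahler structure. The set $\cP$ is a finite union of relatively open polyhedral cones on each of which $L$ and $X^\lambda$ are constant.
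\item Let $y\in\mu^{-1}(\lambda)$ and $q(y)\in X_f$, with $f$ as above. Then $X_f\cong R_u(P)\times Z$, where $Z=X_f/R_u(P)$ is a smooth affine $L^c$-variety. The image of $q(y)$ in $Z$ has closed orbit and stabilizer $K_y^c$. The differential of $q$ identifies the symplectic slice at $y$ with the slice module of this image.
\end{enumerate}
\end{Prop}
\begin{proof}
The map $(k,\eta,v)\mapsto(Pk,v)$ identifies $Y_\lambda$ with the symplectic quotient of $(P\backslash G)\times V$ by $H$. Here $P\backslash G=L\backslash K$ carries the K\"ahler form of the coadjoint orbit of $\lambda$. By the Hilbert--Mumford criterion, semistability of a point is expressed by rational linear inequalities on $\lambda$, and finitely many such inequalities suffice for all points. So $\lambda$ has the same semistable set as some nearby rational $\lambda'$. The $H^c$-invariant sections of the corresponding line bundles are the elements of the spaces $\mathcal R_n$. Now the description of $\cP$ and assertion (1) follow from the Kempf--Ness theorem, see \cite{HL}, \cite{Sj1}.

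The decomposition of $X_f$ is the local structure theorem of \cite{BLV}. The orbits, stabilizers and slice modules for $L^c$ on $Z$ are those for $P$ on $X_f$, hence those for $H^c$ on the corresponding open subset of $(P\backslash G)\times V$. At a zero of the moment map they are as stated, by \cite{Sj1}.
\end{proof}

Let $X_y$ be the model variety of $y$. By Luna's slice theorem \cite{Lu}, $Z$ and $X_y$ have the same complexity, weight lattice and set $\Pi$. In particular, $X$ and $X_y$ have the same complexity and weight lattice.

For a convex manifold or a model, let $R$ be the preimage under $\mu$ of the open face of $\ft_+$ that contains the interior of $\cP$. By \cite{LMTW}, $R$ is connected, $KR$ is open and dense, and the centralizer of this face acts on $R$ through a torus. Looking at the model variety of a general point, we see that this torus is $A$. For a model, $\iota(R)$ is Zariski dense in $\widetilde R$ (compare Lemma \ref{Lem_generic}).

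\section{Local structure in complexity one}\label{S_local}
\subsection{Introduction}
From now on all manifolds and models have complexity one. In Subsection \ref{SS_orbit} we introduce coordinates on orbit spaces. In Subsection \ref{SS_mu} we study a class of maps that is more flexible than the class of isomorphisms.

\subsection{Orbit spaces}\label{SS_orbit}
Let $Y$ be a model. If $\C[X]^G=\C$, we call $Y$ {\it short}, put $C=C_X$ and fix a coordinate $\pi$ on $C$. Otherwise $\C[X]^G=\C[V]^H$ is a normal graded algebra of dimension one, so it is generated by a homogeneous polynomial $\pi$. Then we call $Y$ {\it tall} and put $C=\C$. In both cases $\C(X)^B=\C(\pi)$.

\begin{Lem}\label{Lem_orbit}
\begin{enumerate}
\item Either $Y_\lambda$ is a point, or $\pi\circ q|_{\mu^{-1}(\lambda)}$ induces a homeomorphism $Y_\lambda\to C$. The points $\lambda$ of the second kind form an open set $\cP^t$. It contains the interior of $\cP$ and equals $\cP$ if $Y$ is tall. The resulting invariant map $\pi:\psi^{-1}(\cP^t)\to C$ is smooth, and $(\psi,\pi)$ identifies $\psi^{-1}(\cP^t)/K$ with $\cP^t\times C$.
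\item The type of the orbit $(\lambda,c)$ depends only on $K_\lambda$, $X^\lambda$ and $c$. It is preserved by the action of $\Aut^G(X)$ on $C$.
\item Let $Y$ be tall. If $V^H\ne0$, then $Y=Y_0\times\C$, the map $\pi$ is the second projection, and there are no exceptional orbits. In any case $\pi=0$ on all exceptional orbits.
\item In a convex manifold, the type of a nonexceptional tall orbit over $\lambda$ is determined by $\lambda$, $\cP$ and $\X$.
\end{enumerate}
\end{Lem}
\begin{proof}
The variety $\operatorname{Proj}\bigoplus\mathcal R_n$ is normal. It is projective and surjective over $X\quo G$, and its function field is algebraically closed in $\C(\pi)$. So it is a point or $C$. If $\lambda$ is interior, every eigenfunction divides an element of some $\mathcal R_n$, and we get $C$. If $Y_\lambda\cong C$, then $\pi$ is a $P$-invariant morphism $X^\lambda\to C$, so $\pi\circ q$ is smooth and $L$-invariant on the cross-section near $\mu^{-1}(\lambda)$. Orbits close to a tall orbit lie in a tall model, whence $\cP^t$ is open. The map $(\psi,\pi)$ is a proper continuous bijection. This proves (1). Assertion (2) follows from Proposition \ref{Prop_GIT}(2).

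The first part of (3) is clear. If $\mu_V(v)=0$ and $v\neq0$, then the symplectic slice at $[1,0,v]$ contains the fixed line $\C v$. Hence exceptional orbits are isolated in each reduced space of any manifold. The scalar action of $S^1$ on $V$ preserves types and rotates $\pi$. So an orbit with $\pi\ne0$ is not exceptional.

In (4) the model variety is $X_0\times\C$, where $X_0$ is smooth, affine and spherical. The weight monoid of $X_0$ is the intersection of $\X$ with the tangent cone of $\cP$ at $\lambda$. By Losev's theorem \cite{Lo2} this monoid determines $X_0$. It therefore determines the type, see \cite{Kn5}, Section 2.
\end{proof}

Near a nonexceptional orbit $Y_\lambda$ is a smooth K\"ahler curve, and $\pi$ is a holomorphic coordinate on it.

\begin{Lem}\label{Lem_triv}
Let $M$ be convex, $\lambda_0$ tall, and $F=M_{\lambda_0}$. Fix charts at the exceptional orbits of $F$, and use the functions $\pi$ as smooth coordinates on $F$ at these points. Over a neighborhood $O$ of $\lambda_0$ there is a smooth invariant map $p:\psi^{-1}(O)\to F$ that induces the identity of $F$ and equals $\pi$ near the exceptional orbits of $F$. For small $O$, the map $(\psi,p)$ identifies $\psi^{-1}(O)/K$ with $O\times F$.
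\end{Lem}
\begin{proof}
Near each orbit of $F$ such a map exists by Lemma \ref{Lem_orbit}. Embed $F$ in a Euclidean space, average these maps by an invariant partition of unity, and retract to $F$. For $\lambda$ close to $\lambda_0$, the map $p:M_\lambda\to F$ is a local homeomorphism of degree one.
\end{proof}

We return to a model. By Rosenlicht's theorems, we may choose eigenfunctions $f_1,\dots,f_r$ generating $\C[X]^U$ so that the following holds on $X^\circ=\{f_1\cdots f_r\ne0\}$. The $U$-orbits have constant dimension, and $\pi$ is a smooth geometric quotient by $B$ onto an open set $C^\circ\subset\C$, with a section $s$. We take $E$ over $X^\circ$. For $e\in E$ based at $s(c)$ put $\tau(e)=e(s'(c))$, and extend $\tau$ to a $B$-invariant function on $E$. Then $\nu$ and $\tau$ are linear coordinates on the fibers of $s^*E$. Hence
\begin{equation}\label{eq_E}
\C[E]^B=\C[C^\circ][\nu,\tau].
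\end{equation}

\begin{Lem}\label{Lem_generic}
If $\lambda$ is interior, $y\in\mu^{-1}(\lambda)$ and $\pi(y)\in C^\circ$, then $q(y)\in X^\circ$ and $\iota(y)\in E$.
\end{Lem}
\begin{proof}
Each $f_j$ divides a monomial in $f_1,\dots,f_r$ that lies in some $\mathcal R_n$, $n>0$. For suitable $n$, some monomial in $\mathcal R_n$ is nonzero at $q(y)$. The ratio of the two monomials is a function of $\pi$ without zeros or poles on $C^\circ$. So $f_j(q(y))\ne0$. The covector $\iota(y)$ annihilates $\fu q(y)$ because $\mu(y)\in\ft$.
\end{proof}

\subsection{$\mu$-diffeomorphisms}\label{SS_mu}
A {\it $\mu$-diffeomorphism} is an equivariant diffeomorphism that commutes with the moment maps and preserves the orientation of the reduced surfaces. For tori this notion appears in \cite{KT1}.

\begin{Lem}\label{Lem_interp}
If $\varphi:M_1\to M_2$ is a $\mu$-diffeomorphism, then the forms $\omega^t=(1-t)\omega_1+t\varphi^*\omega_2$, $0\leqslant t\leqslant1$, are nondegenerate. In particular, $\varphi$ preserves types.
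\end{Lem}
\begin{proof}
All $\omega^t$ have the same moment map. So it is enough to check nondegeneracy on the slices $V$. For $\xi\in\fh$, the form $\omega^t(\xi v,w)$ is, up to sign, the Hessian of $(\mu,\xi)$. Hence the forms $\omega^t$ coincide on $\fh V$, which is orthogonal to $V^\fh$ for each of them. If $V^\fh\ne0$, then $V^\fh$ is a complex line and $V^\fh/H$ is a chart of the reduced surface. So $\omega^0$ and $\omega^1$ define the same orientation on $V^\fh$.
\end{proof}

A $\mu$-diffeomorphism of models is {\it linear} if it has the form
$$[k,\eta,v]\mapsto[kn,\Ad(n^{-1})\eta,av],$$
where $n\in K$ and $a$ is $\R$-linear. It is {\it unitary} if $a$ is unitary. A unitary map induces an isomorphism of model varieties commuting with $q$. The unitary automorphisms of $Y$ form a maximal compact subgroup of the reductive group $N_{G\times \operatorname{GL}(V)}(H^c)/H^c$ of $G$-automorphisms of $X$ that commute with the scaling of $V$.

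\begin{Lem}\label{Lem_linear}
Let $\varphi$ be a germ of a $\mu$-diffeomorphism of models that maps the central orbit to the central orbit.
\begin{enumerate}
\item The family $\delta_{1/t}\varphi\delta_t$ extends smoothly to $t=0$, and the limit is linear.
\item The polar decomposition of $a$ deforms a linear map, through linear maps, to a unitary one. If $a$ is orthogonal, or if the models are short, then $a$ is already unitary.
\item These deformations depend smoothly on parameters. Their effect on orbit spaces depends only on the map of orbit spaces induced by $\varphi$.
\end{enumerate}
\end{Lem}
\begin{proof}
Write $\varphi[1,\eta,v]=[\kappa,\eta',v']$, where $\kappa$ and $v'$ are smooth near $0$ and $v'(0)=0$. Then $\eta'=\Ad(\kappa^{-1})\eta$. This gives (1).

As in Lemma \ref{Lem_interp}, $a$ is symplectic on $\fh V$ and preserves the orientation of $V^\fh$. Both properties and equivariance persist along the polar deformation. If $V^\fh=0$, then $\log(a^*a)$ is an $H$-invariant symmetric antilinear operator. It defines a quadratic invariant on $V$, so it vanishes for a short model. This gives (2).

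Two germs inducing the same map of orbit spaces differ by a germ that preserves all orbits. Its conjugates by $\delta_t$ and its linear limit also preserve all orbits. In particular the limit preserves $|v|$, so it is unitary. This gives (3).
\end{proof}

\section{Construction of the bundle of surfaces}\label{S_bundle}
\subsection{Introduction}
In a short model the tall orbits form the space $\cP^t\times C$, which has the obvious extension $\cP\times C$. We have to show that changes of charts respect this extension.

Let $Y$ be a short model and $\lambda_0\in\cP$ a short point. Let $L$ and $Z$ be as in Proposition \ref{Prop_GIT} for $\lambda_0$. Then $C_Z=C_X$ and $\C[Z]^L=\C$. Let $Y'$ be a short model for the group $L$. Objects related to $Y'$ are marked by a prime.

\begin{Prop}\label{Prop_limit}
Let $\varphi$ be an $L$-equivariant open embedding of a neighborhood of the central orbit of $Y'$ into the cross-section $\mu^{-1}(\fl)\subset Y$, with $\mu\circ\varphi=\lambda_0+\mu'$. For small tall $\lambda\in\cP'$, let $\varphi_\lambda:C_{X'}\to C_X$ be the induced homeomorphism of reduced spaces. As $\lambda\to0$, the maps $\varphi_\lambda$ converge uniformly to a map induced by an $L^c$-isomorphism $X'\to Z$. If $\varphi$ depends smoothly on a parameter, the limit exists jointly in $\lambda$ and the parameter.
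\end{Prop}

Note that $\lambda$ may approach other short points much faster than it approaches $0$. So the proposition does not follow from Lemma \ref{Lem_linear}. We first prove convergence in measure, and then improve it by means of quasiconformal maps.

\subsection{An auxiliary result}
Let $Y$ be a short model. For a rational interior point $\lambda$ and $c\in C^\circ$, put $\tau_\lambda(c)=\tau(\iota(y))$, where $y\in\mu^{-1}(\lambda)$ and $\pi(y)=c$.

\begin{Lem}\label{Lem_tau}
As $\lambda\to0$, the functions $\tau_\lambda$ tend to $0$ in $L^1_{loc}(C^\circ)$.
\end{Lem}
\begin{proof}
For $b\in B$, $k\in K$ and $v\in V$ put
$$\Psi(bk,v)=\tfrac12|v|^2-\log|\lambda(b)|.$$
This is the Kempf--Ness function for $(P\backslash G)\times V$. Let $\overline\Psi$ be the function on $X$ obtained by taking its infimum along $H^c$-orbits. For $y=[k,\eta,v]\in\mu^{-1}(\lambda)$ the infimum is attained at $(k,v)$, and there $2\partial\Psi=(-i\eta,\langle\cdot,v\rangle)$. So $\iota(y)=2\partial\overline\Psi(q(y))$ if $y$ is nonexceptional. The form $\partial\overline\Psi$ is $B$-invariant. Put $u=\overline\Psi\circ s$. By Lemma \ref{Lem_generic}, $\tau_\lambda=2\,\partial u/\partial c$ outside a finite set.

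The function $u$ is a continuous potential of the reduced K\"ahler form, so it is subharmonic on $C^\circ$. Let $p\in C\setminus C^\circ$, and let $z$ be a local coordinate at $p$. If $f$ is a monomial in the $f_j$ of weight $n\lambda$, then $|f|e^{-n\overline\Psi}$ is $B$-invariant. It defines a continuous function on $Y_\lambda=C$, which is nonzero at $p$ for some $f$. Hence
$$u=d_p(\lambda)\log|z|+O(1),\qquad d_p(\lambda)=\min_{n,f}\ n^{-1}\operatorname{ord}_p(f\circ s).$$
The number $d_p(\lambda)$ is the value of a linear program in the exponents of $f$. So it is a homogeneous piecewise linear function of $\lambda$, and $d_p(\lambda)=O(|\lambda|)$.

Thus the Laplacian of $u$ on the sphere $C$ is the sum of a positive measure and of point masses $2\pi d_p(\lambda)$ at the finitely many points $p$. Its total mass is zero, so its total variation is $O(|\lambda|)$. The gradient of the Green function of the sphere is integrable. Therefore $\|du\|_{L^1(C)}=O(|\lambda|)$.
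\end{proof}

\subsection{Proof of Proposition \ref{Prop_limit}}
\begin{proof}
The proof is in three steps.

{\it Step 1.} We construct the limit. Let $g$ be the composition of $q\circ\varphi$ with the projection $X_f\to Z$. It is a smooth $L$-equivariant map, defined near the central orbit of $Y'$. We use the coordinates $\xi=\eta-\mu_{V'}(v)$ and $v$ on the fiber of $Y'$ over the base point of $L/H'$.

Let $\mathcal U\subset\C[Z]$ be a finite dimensional submodule. Then $g$ defines a smooth equivariant map $F:Y'\to\mathcal U^*$. In the Taylor series of $F$ at $\xi=0$, $v=0$, put $\xi=0$ and $\bar v=0$. We get an $H'$-equivariant formal holomorphic map $V'\to\mathcal U^*$. It is a polynomial, because $\C[V']^{H'}=\C$. In this way every $f\in\C[Z]$ yields a function $f^\flat\in\C[X']$, and $f\mapsto f^\flat$ is an equivariant algebra homomorphism. Let $\gamma:X'\to Z$ be the corresponding morphism.

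By Proposition \ref{Prop_GIT}(2), $\gamma$ maps the closed orbit isomorphically onto the closed orbit. On slice modules it induces the $\C$-linear part of the map of symplectic slices given by $d\varphi$. That map is unitary, by the proof of Lemma \ref{Lem_linear}(2). Neither $X'$ nor $Z$ has nonconstant invariants. So $\gamma$ is an isomorphism by Luna's fundamental lemma \cite{Lu}.

{\it Step 2.} We show that $\varphi_\lambda$ converges in measure to the map induced by $\gamma$ when $\lambda\to0$ through rational interior points. By Malgrange's theorem \cite{Po}, $F$ is a finite linear combination of polynomial equivariant maps, with smooth invariant coefficients $a_j$. Take these polynomial maps homogeneous in $(\xi,\bar v)$. For an eigenfunction $f\in\mathcal U$ we obtain
$$f\circ g=\sum_j a_j\cdot(h_j\circ\iota').$$
Here the $h_j$ are eigenfunctions on $T^*X'$ of the same weight as $f$, homogeneous along the fibers. Putting $\xi=0$, $\bar v=0$ in the Taylor series of $a_j$ gives the constant $a_j(0)$. Hence $f^\flat=\sum_{\deg h_j=0}a_j(0)h_j$.

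By (\ref{eq_E}), the restriction of $h_j/f^\flat$ to $E'$ is a homogeneous polynomial of degree $\deg h_j$ in $\nu,\tau$, whose coefficients are rational functions of $c$. On $Y'_\lambda$ we have $\nu=-i\lambda$ and $\tau=\tau_\lambda$. Moreover $a_j\to a_j(0)$ uniformly on $Y'_\lambda$, since $Y'$ is short. By Lemma \ref{Lem_tau}, the function $(f\circ g)/(f^\flat\circ q')$ on $Y'_\lambda=C_{X'}$ tends to $1$ in measure. The coordinate $\pi$ on $C_Z$ is a ratio of two eigenfunctions, so our claim follows.

{\it Step 3.} We show that the maps $\varphi_\lambda$ are uniformly quasiconformal. Fix an invariant Riemannian metric on $Y$. For $\lambda\in\ft_+$ and $\zeta\in\fk$ put $|\zeta|_\lambda^2=\sum_{\alpha>0}(\lambda,\alpha)|\zeta_\alpha|^2$, where the $\zeta_\alpha$ are the root components. Up to a constant factor this is the K\"ahler norm on the coadjoint orbit. For $y\in\mu^{-1}(\lambda)$ and $w\in\ker d_y\mu$ put
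$$N(w)^2=\inf_{\zeta\in\fk}\bigl(|w+\zeta y|^2+|\zeta|_\lambda^2\bigr).$$
Use the coordinates $(k,\mu,v)$ on $K\times\fk\times V$ and the right trivialization of $TK$. Then $w$ is represented by a vector $(\zeta_0,0,v_0)$, and $\zeta y$ by $(\zeta,[\zeta,\lambda],0)$. For bounded $\lambda$ we have $|[\zeta,\lambda]|=O(|\zeta|_\lambda)$ and $|\zeta|_\lambda=O(|\zeta|)$. So, uniformly for $y$ in a compact set, $N(w)^2$ is comparable with the infimum of $|\zeta_0|^2_\lambda+|v_0|^2$ over all representatives of $w$. This infimum is comparable with the square of the reduced K\"ahler norm of $w$.

The same holds for $Y'$. The map $\varphi$ is equivariant and bi-Lipschitz near the central orbit. For a root $\alpha$ of $L$ we have $(\lambda_0+\lambda,\alpha)=(\lambda,\alpha)$. For the other positive roots, $(\lambda_0+\lambda,\alpha)$ is bounded away from zero. Hence $N(d\varphi(w))$ and $N'(w)$ are uniformly comparable. So the dilatation of $\varphi_\lambda$ is bounded by a constant independent of $\lambda$, outside a finite and therefore removable set.

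A sequence of uniformly quasiconformal homeomorphisms of the sphere has a subsequence that converges either uniformly to a homeomorphism, or to a constant locally uniformly outside one point; see \cite{LeVi}, Chapter II, \S5. By Step 2 only the first case occurs, and the limit is induced by $\gamma$. Rational interior points are dense among tall points, so the convergence holds along all tall $\lambda$.

If there is a parameter, the $a_j$ may be chosen smooth in it, and all estimates are locally uniform in it. This proves the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{Thm_bundle}}
\begin{proof}
Over the tall points, local triviality is Lemma \ref{Lem_triv}. A chart at a short orbit covers $\psi^{-1}(O)$ for some open $O\subset\cP$, because $\psi$ is proper. It identifies the tall part of the orbit space with a dense subset of $O\times C$. The transition function of two such charts is a continuous map from the tall part of $O_1\cap O_2$ to the space of homeomorphisms $C_1\to C_2$. Let $\lambda_0\in O_1\cap O_2$ be short. Compare both charts with a chart at $\lambda_0$. By Proposition \ref{Prop_limit}, the transition function has a limit at $\lambda_0$, and this limit is a homeomorphism. So the transition function extends continuously to $O_1\cap O_2$, and the spaces $O\times C$ glue with the tall part to a bundle. The last assertion of the theorem is the case $\lambda_0=0$ of the proposition.
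\end{proof}

\begin{Rem}\label{Rem_functor}
Proposition \ref{Prop_limit} gives two more facts. First, a smooth family of $\mu$-diffeomorphisms induces a continuous family of homeomorphisms of the bundles $\hQ$, and these restrict to isomorphisms of skeleta. Second, for a short model we have $\hQ(Y)=\cP\times C$. Over a short point $\lambda$, the identifications of Theorem \ref{Thm_bundle} are those induced by isomorphisms of the model variety with $Z=X^\lambda/R_u(P)$.
\end{Rem}

\section{The root system of a Hamiltonian manifold}\label{S_roots}
\subsection{Introduction}
The goal of this section is to prove the following two propositions. The first one is used to prove the second.

\begin{Prop}\label{Prop_roots}
Let $M$ be convex. There is a linearly independent set $\Pi\subset\X$ with the following properties. Each $\sigma\in\Pi$ is nonnegative on $\cP$ and vanishes on a nonempty face $\cP_\sigma$. If $X$ is the model variety of an orbit over $\lambda$, then $\Pi_X=\{\sigma\in\Pi\mid\lambda\in\cP_\sigma\}$.
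\end{Prop}

\begin{Prop}\label{Prop_lift}
Let $M_1,M_2$ be admissible, and let $\varphi:M_1/K\to M_2/K$ be a homeomorphism that is locally induced by $\mu$-diffeomorphisms. Suppose that $\rho_1=\rho_2$ or that there is a short orbit. Then $\varphi$ is induced by a $\mu$-diffeomorphism, which is isotopic through $\mu$-diffeomorphisms to an isomorphism.
\end{Prop}

\subsection{Central automorphisms}
A {\it gauge transformation} is a $\mu$-diffeomorphism that preserves every orbit. At general points of $R$ it is given by an $A$-valued function. So gauge transformations commute with each other. For $t\in A$ define a gauge transformation $g_t$ of $KR$ by $g_t(ky)=kty$, where $k\in K$ and $y\in R$.

\begin{Lem}\label{Lem_central}
Let $Y$ be a model. The map $g_t$ extends to a gauge transformation near the central orbit iff $\sigma(t)=1$ for all $\sigma\in\Pi_X$. These extensions are precisely the linear gauge transformations.
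\end{Lem}
\begin{proof}
An extension of $g_t$ commutes with the maps $\delta_s$, so it is linear by Lemma \ref{Lem_linear}. A linear gauge transformation $g$ is unitary, so it induces an automorphism $\gamma$ of $X$. This automorphism fixes $\pi$. By Lemma \ref{Lem_generic}, each $(f_j\circ\gamma)/f_j$ is a rational function of $\pi$ of absolute value one on $C^\circ$. So it is constant. Hence $\gamma$ is the central automorphism given by some $t\in A$, and $g=g_t$.

Conversely, let $t\in A$ be a central automorphism. It commutes with all $G$-automorphisms and lies in a compact group of them. So it comes from a unitary automorphism $g$ of $Y$. Since $g$ preserves $\psi$ and $\pi$, it is a gauge transformation. It remains to apply Proposition \ref{Prop_Knop1}.
\end{proof}

\subsection{Localization of roots}
\begin{Lem}\label{Lem_local}
Let $Y$ be a model, $\lambda\in\cP$ and $y\in\mu^{-1}(\lambda)$. Then $\Pi_{X_y}=\{\sigma\in\Pi_X\mid(\sigma,\lambda)=0\}$.
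\end{Lem}
\begin{proof}
{\it Step 1.} Let $L,P,Z$ be as in Proposition \ref{Prop_GIT}, so that $\Pi_{X_y}=\Pi_Z$. Suppose that $\chi_1+\chi_2-\chi_3$ lies in the root lattice of $L$. Then a $G$-map of irreducible modules $V(\chi_1)\otimes V(\chi_2)\to V(\chi_3)$ is nonzero iff it is nonzero on the tensor product of the spaces of $R_u(P)$-invariants. Hence the tails of $Z$ are the tails of $X$ orthogonal to $\lambda$. By Proposition \ref{Prop_Knop1}, $\Pi_Z$ consists of positive integral multiples $n_\sigma\sigma$ of those $\sigma\in\Pi_X$ that are orthogonal to $\lambda$. Integrality of coroots gives $n_\sigma\leqslant2$.

Assume that $n_\sigma=2$ for some $\sigma$. Choose $\zeta\in\Lie A$ that is killed by all roots in $\Pi_X$ except $\sigma$, such that $t=\exp\zeta$ satisfies $\sigma(t)=-1$. By Lemma \ref{Lem_central}, $g_t$ extends smoothly near $y$ but not near the central orbit. The coroot $\sigma^\vee$ is even on $\X$, so $t$ is fixed by $W_X$. By Proposition \ref{Prop_Knop2}, $g_t$ complexifies to a $G$-automorphism $\widetilde g$ of $\widehat\psi^{-1}(\fa^r/W_X)$.

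Let $D\subset T^*X$ be the set where the rational map $\widetilde g$ is not regular. Since $T^*X$ is smooth and affine, $D$ is a divisor. It is not empty, because $g_t$ does not extend to $Y$. It does not contain $\iota(y)$. Indeed, a rational function that is smooth near a point of a real form is regular there, as one sees from its Taylor series.

{\it Step 2.} We show that $D$ is a union of fibers of $\widehat\psi$. The divisor $D$ is stable under $G$ and under complex conjugation. Equivariant line bundles on $T^*X$ correspond to characters of $H$, and conjugation inverts a character. So $2D$ is the divisor of a $G$-invariant regular function $F$.

The restriction of $F$ to $E$ does not vanish where $\nu\in\fa^r$. By (\ref{eq_E}) it has the form $f(c)F_0(\nu)$, where $F_0$ is a product of linear forms. For an interior point $\lambda_1$, the function $F\circ\iota$ is continuous and nowhere zero on $Y_{\lambda_1}=C$. By Lemma \ref{Lem_generic}, $f$ has no zeros or poles on $C$. So we may assume that $f=1$. Proposition \ref{Prop_Knop2} now shows that $F_0$ is $W_X$-invariant and $F=F_0\circ\widehat\psi$.

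{\it Step 3.} Let $\nu_0$ be a general point of a hyperplane on which $F_0$ vanishes. Since $F_0(\lambda)\ne0$, this hyperplane is not $W_X$-conjugate to $\sigma^\perp$. After conjugation, the stabilizer of $\nu_0$ in $W_X$ is trivial or is generated by a simple reflection other than $s_\sigma$. In both cases it fixes $\zeta$. So the linear function $\zeta$ on $\fa$ descends to a holomorphic function near the image of $\nu_0$ in $\fa/W_X$.

Consider the Hamiltonian vector field of the pullback of this function to $T^*X$. It is $G$-invariant. On the part of $\widetilde R$ lying over a neighborhood of $\nu_0$, it generates the action of $\exp(s\zeta)$. So it kills invariant functions. It therefore acts on the coherent sheaves of covariants by endomorphisms that are linear over the invariants, and can be integrated for all times (compare \cite{Kn3}, Section 4). Its flow at time $1$ extends $\widetilde g$ holomorphically across the nonempty fiber of $\widehat\psi$ over $\nu_0$. This fiber lies in $D$, which is a contradiction.
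\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_roots}]
By Lemma \ref{Lem_local} and the connectedness of $M_\lambda$, the set $\Pi_X$ depends only on $\lambda$. Denote it by $\Pi_\lambda$. Since $\psi$ is proper, $\Pi_{\lambda'}=\{\sigma\in\Pi_\lambda\mid(\sigma,\lambda')=0\}$ for $\lambda'$ close to $\lambda$. Put $\Pi=\bigcup\Pi_\lambda$. Any $\sigma\in\Pi$ is a nonnegative combination of positive roots of $K$, so it is nonnegative on $\cP$. The set of $\lambda$ with $\sigma\in\Pi_\lambda$ is open and closed in the face $\cP_\sigma=\cP\cap\sigma^\perp$. So it coincides with this face.

All elements of $\Pi$ lie in an open half-space. So for linear independence it suffices to check that $(\sigma,\sigma')\leqslant0$ for $\sigma\neq\sigma'$. This holds if $\cP_\sigma$ meets $\cP_{\sigma'}$, since both roots then lie in one base $\Pi_\lambda$. Suppose that the faces are disjoint. The reflections $s_\sigma,s_{\sigma'}$ act on the affine span of $\cP$ as elements of the Weyl group of $K$. They generate a finite dihedral group, and no two points of $\cP$ are conjugate under it. So $\cP$ lies in one of its chambers. A mirror that is not a wall meets this chamber only in the intersection of all mirrors. Since $\cP_\sigma$ and $\cP_{\sigma'}$ are nonempty and disjoint, $\sigma^\perp$ and $\sigma'^\perp$ are the two walls. Hence $(\sigma,\sigma')\leqslant0$.
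\end{proof}

\subsection{Proof of Proposition \ref{Prop_lift}}
\begin{proof}
Put $Q=M_1/K$. Let $\cZ$ be the subsheaf of the constant sheaf $A$ on $\cP$ with stalks $\bigcap_{\sigma\in\Pi_\lambda}\ker\sigma$. Let $\fz$ be the analogous subsheaf of $\Lie A$. By Proposition \ref{Prop_roots} there is an exact sequence
$$0\to\cZ\to A\to\bigoplus_{\sigma\in\Pi}(S^1)_{\cP_\sigma}\to0,$$
which remains exact on global sections. The sets $\cP$ and $\cP_\sigma$ are convex. So $\cZ$ has no higher cohomology, and the same is true of $\fz$.

The proper map $\psi:Q\to\cP$ has points and spheres as fibers. By the Leray spectral sequence, $H^1(Q,\psi^{-1}\cZ)=0$. Further, $H^2(Q,\psi^{-1}\fz)$ embeds into the space of constant $\Lie A$-valued functions on $\cP$ that vanish at short points. So a class in this group is zero if there is a short point, or if its restriction to one tall fiber is zero. The same holds for $H^2(Q,\R)$.

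Let $\cG$ be the sheaf of gauge transformations on $Q$. Let $\cV$ be the fine sheaf of invariant vector fields that are tangent to the orbits and preserve $\mu$. The map $(t,\theta)\mapsto g_t\exp\theta$ gives an exact sequence
\begin{equation}\label{eq_gauge}
0\to\psi^{-1}\fz\to\psi^{-1}\cZ\oplus\cV\to\cG\to0.
\end{equation}
Indeed, by Lemmas \ref{Lem_linear} and \ref{Lem_central}, a germ in $\cG$ is joined to some $g_t$ by a smooth path in $\cG$. Since $\cG$ is abelian, the germ equals $g_t\exp\theta$, where $\theta$ is the integral of the velocity of the path. If $g_t\exp\theta=1$, then $\theta$ is given by a constant element of $\Lie A$ on the part of $R$ where $A$ acts freely, since that part is connected near the orbit. By Lemma \ref{Lem_central}, this element lies in the stalk of $\fz$.

The local lifts of $\varphi$ form a $\cG$-torsor. By (\ref{eq_gauge}), its class is determined by its image in $H^2(Q,\psi^{-1}\fz)$. Over a general $\lambda$, the sheaf $\cG$ consists of the smooth $A$-valued functions, and the exponential sequence of $A$ maps to (\ref{eq_gauge}). So the restriction of this image to the fiber over $\lambda$ is the difference of the real Chern classes of the two orbibundles $\mu^{-1}(\lambda)\to(M_j)_\lambda$. By \cite{DH}, this difference is $d\rho_2-d\rho_1$ up to a constant factor. Hence the torsor is trivial, and $\varphi$ lifts to a $\mu$-diffeomorphism $\Phi$.

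The form $\Phi^*\omega_2-\omega_1$ is closed and basic. Basic forms compute $H^*(Q,\R)$, see \cite{Ko}. The integral of our form over a general fiber is $\rho_2-\rho_1$. So its class vanishes, and it equals $d\beta$ with $\beta$ basic. By Lemma \ref{Lem_interp} we may apply Moser's method. The vector fields dual to $-\beta$ with respect to the forms $\omega^t$ are invariant and preserve $\mu$. Their flow exists because $\psi$ is proper, and it gives the required isotopy.
\end{proof}

\section{Proofs of the main theorems}\label{S_main}
\subsection{Introduction}
Let $M_1,M_2$ be admissible manifolds with the same $\cP$ and $\X$. An {\it equivalence} is a homeomorphism $\hQ(M_1)\to\hQ(M_2)$ over $\cP$ that preserves the orientation of the fibers and restricts to an isomorphism of skeleta. By Lemma \ref{Lem_orbit}(4), it preserves the types of all tall orbits. The following theorem does not require compactness.

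\begin{Thm}\label{Thm_equiv}
Suppose that $\rho_1=\rho_2$ or that there is a short orbit. Then every equivalence is homotopic, through equivalences, to one induced by an isomorphism $M_1\to M_2$.
\end{Thm}

It is proved in Subsection \ref{SS_lift}. In Subsection \ref{SS_paint} we deduce Theorems \ref{Thm_unique} and \ref{Thm_exist}. The example for Corollary \ref{Cor_example} is given in Subsection \ref{SS_example}.

\subsection{Liftable equivalences}\label{SS_lift}
We consider continuous families of equivalences, defined over an open subset of $\cP$ and parametrized by a compact polyhedron. A family is {\it liftable} if the polyhedron has a triangulation with the following property: over each simplex, locally in the parameter and on $M_1/K$, the family is induced by a smooth family of $\mu$-diffeomorphisms.

\begin{Lem}\label{Lem_stalk}
Let $\lambda_0\in\cP$. Consider a family of equivalences near $\lambda_0$ that is parametrized by a simplex and is liftable over its boundary. Over a smaller neighborhood of $\lambda_0$, it is homotopic relative to the boundary to a liftable family.
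\end{Lem}
\begin{proof}
Germs at $\lambda_0$ of families form a Kan complex $\cH$, and liftable families form a Kan subcomplex $\cD$. We must show that the inclusion is a weak equivalence. We may assume that $\lambda_0=0$ and $\cH\neq\varnothing$.

{\it The case of a short point.} Both manifolds are given by the same short model. Let $\Gamma$ be the image of $\Aut^G(X)$ in $\Aut(C)$, and let $\Gamma_0$ be the image of the group of unitary automorphisms. The isotypic components of $\C[X]$ are finite dimensional, so $\Aut^G(X)$ is a linear algebraic group. The kernel of its action on the normal bundle of the closed orbit is contracted by the scaling of $V$, so it is unipotent. Hence $\Gamma_0$ is a maximal compact subgroup of $\Gamma$.

By Lemma \ref{Lem_linear} and Remark \ref{Rem_functor}, $\cD$ deformation retracts to the complex of piecewise smooth simplices in $\Gamma_0$. An equivalence has the form $(\lambda,c)\mapsto(\lambda,h_\lambda(c))$ with $h_0\in\Gamma$. The set $X^\lambda$ depends only on the ray of $\lambda$ and is stable under $\Aut^G(X)$. By Lemma \ref{Lem_orbit}(2) and Remark \ref{Rem_functor}, the maps
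\begin{equation}\label{eq_Alex}
(\lambda,c)\mapsto(\lambda,h_{t\lambda}(c)),\qquad 0\leqslant t\leqslant1,
\end{equation}
are equivalences. So $\cH$ deformation retracts to the singular complex of $\Gamma$. It remains to note that $\Gamma_0\to\Gamma$ is a homotopy equivalence.

{\it The case of a tall point.} Let $F_1,F_2$ be the reduced spaces at $0$. Trivialize both orbit spaces by Lemma \ref{Lem_triv}, using the same model and the same $\pi$ for exceptional orbits of the same type. Let $\cF$ be the singular complex of the space of homeomorphisms $F_1\to F_2$ that preserve orientation and types. Formula (\ref{eq_Alex}) shows that the restriction map $\cH\to\cF$ is a homotopy equivalence.

Let $\cF'\subset\cF$ consist of the piecewise smooth families of diffeomorphisms that are rotations of $\pi$ near the exceptional points. This inclusion is a weak equivalence, by the theorems of Kneser \cite{Kne} and Smale \cite{Sm} and the fibrations over configuration spaces. Let $\cD'\subset\cD$ consist of the families that have the form $(\lambda,\pi)\mapsto(\lambda,e^{i\theta}\pi)$ near each exceptional orbit of $F_1$, with $\theta$ depending only on the parameter. It is enough to show that $\cD'\to\cD$ and $\cD'\to\cF'$ are weak equivalences.

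Let $\varphi_s$ be a simplex of $\cD$ with boundary in $\cD'$. Near an exceptional orbit of $F_1$, Lemma \ref{Lem_linear} gives a homotopy $\varphi_{s,t}$ from $\varphi_s$ to a rotation, which is stationary for boundary values of $s$. The isotopy $\varphi_s^{-1}\varphi_{s,t}$ is induced by invariant vector fields that preserve $\mu$. By a partition of unity in $s$, we may take them smooth in $(s,t)$ over each simplex of the triangulation. Two choices differ by a field tangent to the orbits. Multiply these fields by one invariant cut-off function with small support, and integrate. This deforms $\varphi_s$ into $\cD'$ relative to the boundary.

A family $h$ in $\cF'$ gives the family $\mathrm{id}\times h$. It is liftable near exceptional orbits by means of the scalar action of $S^1$ on $V$. Near the other orbits it is liftable by Lemma \ref{Lem_orbit}(3): if $p$ is a smooth invariant function on $Y_0\times\C$ that is an orientation preserving local diffeomorphism in $z\in\C$, then $(y,z)\mapsto(y,p(y,z))$ is a local $\mu$-diffeomorphism. So we get a section of $\cD'\to\cF'$. Let $\varphi$ be a family in $\cD'$ with restriction $h$. It agrees with $\mathrm{id}\times h$ on $F_1$ and near the exceptional orbits of $F_1$. Elsewhere the two are $C^1$-close on nearby fibers. Joining them along short geodesics of $F_2$, we get a homotopy in $\cD'$. So the section is a homotopy inverse.
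\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_equiv}]
By Proposition \ref{Prop_lift} and Remark \ref{Rem_functor}, it is enough to deform a given equivalence $h$ to a liftable one.

Let $(O_i)$ be a locally finite open cover of $\cP$. For a simplex $I$ of its nerve put $O_I=\bigcap_{i\in I}O_i$. A {\it $k$-system} assigns to each simplex $I$ of dimension at most $k$ a homotopy over $O_I$, from the constant family $h$ parametrized by $I$ to a liftable family. These homotopies must be compatible with passing to faces. Systems pull back to refinements.

Suppose that a $(k-1)$-system is given. Choose an open cover $(O_i')$ with $\overline{O_i'}\subset O_i$. A point $\lambda$ lies in $\bigcap_{i\in I}\overline{O'_i}$ for finitely many $k$-simplices $I$. By Lemma \ref{Lem_stalk}, the system extends to all these simplices over a neighborhood $O(\lambda)$ of $\lambda$. We may assume that $O(\lambda)$ meets $O_i'$ only if $\lambda\in\overline{O_i'}$. On a locally finite common refinement of $(O_i')$ and $(O(\lambda))$ we then get a $k$-system. We continue until $k=\dim\cP$ and pass to a refinement whose nerve has dimension at most $\dim\cP$. Now the system is defined on the whole nerve.

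A partition of unity gives a continuous map $\chi$ from $\cP$ to the nerve. Subdivide the nerve so that the liftable families have smooth local lifts over each simplex. Take a smooth partition of unity subordinate to the preimages under $\chi$ of the open stars of the subdivision. It gives a map $\chi'$ that is locally a smooth map into one closed simplex of the subdivision. Moreover, $\chi'(\lambda)$ lies in a simplex $I$ with $\lambda\in O_I$.

On the fiber over $\lambda$, apply the homotopy with parameter $\chi'(\lambda)$. We get a homotopy of equivalences starting at $h$. Its end is locally induced by maps $x\mapsto\Phi_{\chi'(\psi(x))}(x)$, where $\Phi_s$ is a smooth family of $\mu$-diffeomorphisms. Since each $\Phi_s$ preserves $\psi$, these maps are $\mu$-diffeomorphisms.
\end{proof}

\subsection{Proofs of Theorems \ref{Thm_unique}, \ref{Thm_exist}}\label{SS_paint}
\begin{Lem}\label{Lem_paint}
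Let $S$ be a skeleton over a compact convex polytope $\cP$, embedded into $\cP\times S^2$ by a painting $f_0$. Every homotopy of paintings $f_t$ extends to an isotopy of $\cP\times S^2$ over $\cP$.
\end{Lem}
\begin{proof}
By Proposition \ref{Prop_GIT}(1) and Lemma \ref{Lem_orbit}, the short points form a subpolyhedron $\cP^s$. Let $r$ be a retraction of a neighborhood onto $\cP^s$. Let $\kappa$ be a cut-off function supported in this neighborhood and equal to $1$ on $\cP^s$. Act on the fiber over $\lambda$ by the homeomorphism that $f_{t\kappa(\lambda)}$ induces over $r(\lambda)$. This reduces the lemma to the case when the homotopy is stationary over $\cP^s$.

Let $S'$ be the closure in $S$ of the set of exceptional orbits. By Proposition \ref{Prop_GIT}(1) and Lemma \ref{Lem_orbit}, locally over $\cP$ it is a finite disjoint union of continuous sections over closed subsets. By compactness, the images under $f_t$ of two points of $S'$ in one fiber stay at a distance bounded below. Subdividing the time interval, we may assume that all displacements are small compared with this bound. Extend the displacement vectors of the points of $S'$ by Tietze's theorem, bump functions on $S^2$ and a partition of unity on $\cP$. We obtain a continuous family of $C^1$-small vector fields on $S^2$ that vanish over $\cP^s$. Composing them with the Riemannian exponential map gives the isotopy.
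\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_unique}]
The conditions are necessary by Remark \ref{Rem_functor}. If they hold, then by Lemma \ref{Lem_paint} the isomorphism of skeleta extends to an equivalence. Now apply Theorem \ref{Thm_equiv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_exist}]
Embed $S$ into $\cP\times S^2$ by the given painting. Call a convex open set $O\subset\cP$ {\it good} if there are an admissible manifold $M$ with invariants $O,\X,\rho|_O$ and an orientation preserving trivialization $\hQ(M)\to O\times S^2$ that induces an isomorphism of skeleta.

Every point $\lambda_0$ has a good neighborhood. Indeed, take a local realization. Trivialize its bundle by a chart if $\lambda_0$ is short, and by Lemma \ref{Lem_triv} otherwise. Near $\lambda_0$ the skeleton is stable under the maps $(\lambda,c)\mapsto(\lambda_0+t(\lambda-\lambda_0),c)$, $0\leqslant t\leqslant 1$. So any painting is locally homotopic to one that depends only on $c$. Any two such paintings are homotopic, because the configuration spaces of $S^2$ and its group of orientation preserving homeomorphisms are connected. Now apply Lemma \ref{Lem_paint}.

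Let $O=O_1\cup O_2$, where $O_1,O_2$ are good and are cut out of $O$ by two overlapping open half-spaces with parallel boundaries. Let $M_j,h_j$ be the corresponding manifolds and trivializations. By Theorem \ref{Thm_equiv}, over $O_1\cap O_2$ the equivalence $h_2^{-1}h_1$ is homotopic to one induced by an isomorphism. Glue $M_1$ and $M_2$ by this isomorphism. Run the homotopy across the strip $O_1\cap O_2$ to join $h_1$ with $h_2$. We see that $O$ is good.

Convex open subsets of good sets are good. If $\cP$ were not good, repeated bisection would give arbitrarily small sets that are not good. This is impossible, since $\cP$ is compact.
\end{proof}

\subsection{Proof of Corollary \ref{Cor_example}}\label{SS_example}
\begin{proof}
Identify the Weyl chamber of $\SO(3)$ with $\R_{\geqslant0}$ so that the positive root is $1$. For $t\in\R^2$ put $\ell_1=t_1$, $\ell_2=t_2$, $\ell_3=1-t_1-t_2$. Let $N_0$ be the symplectic toric manifold of $S^1\times(S^1)^2$ with the polytope
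$$0\leqslant s\leqslant 1,\qquad s+\ell_j(t)\geqslant0\quad(j=1,2,3).$$
Let $\SO(2)$ act on $N_0$ through the first circle, with moment map $s+\frac12$. Form the induced Hamiltonian manifold $\SO(3)*_{\SO(2)}N_0$. Let $M$ be its product with the coadjoint orbit of $\frac12$. Then $M$ is a multiplicity free $(K\times S^1)$-manifold of dimension $10$. In the coordinates $(\lambda,t,s)$ its polytope is
$$\max(0,\lambda-1,-\ell_1,-\ell_2,-\ell_3)\leqslant s\leqslant\min(1,\lambda).$$
As a $K$-manifold, $M$ has complexity one. The circle $S^1$ rotates each tall reduced sphere, with moment map $s$. For $\lambda>0$ the cross-section is toric, and the primitive normal of every facet has $s$-coordinate $\pm1$. So a tall orbit is exceptional iff it lies over at least two facets.

Let $D$ be the triangle $\{\ell_j\geqslant0\}$. The facet $s=0$ projects onto the prism $[0,1]\times D\subset\cP$. The bottom of the prism is short. Over the sides and the top, the orbit with $s=0$ is exceptional. Over the sides, for $0<\lambda<1$, it is the only exceptional orbit.

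Take a $(K\times S^1)$-equivariant chart at a point of the bottom. In it the submanifold $s=0$ corresponds to a spherical $G$-stable divisor of $X$, and $\pi$ is constant on this divisor. So the section $s=0$ of $\hQ(M)$ extends continuously over the bottom. Its restriction to the boundary of the prism is a $2$-sphere $\Sigma\subset S$.

Every automorphism of $S$ fixes $\Sigma$ pointwise. This is clear over the sides, and follows by connectedness over the top. Over an interior point of the bottom, $X=(\SO_3(\C)*_{\C^\times}\C)\times(\C^\times)^2$. Here our divisor is the closed orbit, so it is preserved by all automorphisms. Thus the degree of a painting on $\Sigma$ is an invariant of the corresponding manifold.

The painting $f$ of $M$ may be changed arbitrarily inside a small disc in one side of $\Sigma$. So we get paintings $f_d$ of every degree $d\in\Z$. By Theorem \ref{Thm_exist} they define manifolds $M_d$, and these are pairwise nonisomorphic.

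Choose a rectangle in that side which contains the disc, has one edge on the bottom, and avoids the other edges of the prism. Remove its bottom edge and call the result $I$. The set $I$ deformation retracts to the three remaining edges, where $f_d=f$. Hence $f_d|_I$ is homotopic to $f|_I$ relative to these edges. Lift the homotopy to a family of maps $r_u:I\to\SO(3)$, $0\leqslant u\leqslant1$, equal to $1$ on these edges, with $r_0=1$ and $f_d=r_1f$ on $I$.

Thicken $I$ slightly in the normal direction, letting $u$ decrease from $1$ to $0$ as we move away from $I$, and extend by $1$. We obtain a continuous map from the set of tall points to $\SO(3)$ that carries $f$ to $f_d$. This set is convex, because $\rho$ is concave. By Theorem \ref{Thm_equiv}, the tall parts of $M$ and $M_d$ are isomorphic.
\end{proof}

\end{document}
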